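\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\F{{\mathbb F}}
\def\kk{\Bbbk}\def\SSp{\operatorname{SS}}\def\RHom{\operatorname{RHom}}
\def\sHom{\mathcal{H}om}\def\pr{\operatorname{pr}}
\def\cE{{\mathcal E}}\def\cD{{\mathcal D}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}

\begin{document}
\title{Reeb chords in unit cotangent bundles and the homotopy groups of the base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnold's chord conjecture for Legendrian spheres in the unit cotangent bundle of every closed manifold. Over a negatively curved base, we prove it for every Legendrian whose fundamental group maps into a convex cocompact subgroup of infinite index, in particular for all Legendrian tori. The proofs use sheaves on the universal cover and the mod $p$ homology of double loop spaces.
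\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
We study Reeb chords in unit cotangent bundles of closed manifolds. Let us begin with the problem. A closed Legendrian submanifold $\Lambda$ of a closed cooriented contact manifold has the \emph{chord property} if, for every contact form defining the contact structure, some Reeb trajectory of positive length starts and ends on $\Lambda$. Arnold's chord conjecture \cite{Ar} asks whether this always holds. It is the relative form of the Weinstein conjecture, and in cotangent bundles one hopes to derive both from the topology of the base.

The following notation is used throughout.
\begin{itemize}
\item $M$ is a closed connected manifold of dimension $n\ge2$, $\Gamma:=\pi_1(M)$, and $X$ is the universal cover.
\item $\pi_M:T^*M\to M$ is the projection, $\lambda$ is the canonical $1$-form, and $S^*M:=(T^*M\setminus M)/\R_{>0}$. Subsets of $S^*M$ are identified with conic subsets of $T^*M\setminus M$.
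\item A contact form on $S^*M$ is given by a positive function $h$ on $T^*M\setminus M$, homogeneous of degree one. Its Reeb flow is the Hamiltonian flow $\varphi^t$ of $h$.
\item $\Lambda\subset S^*M$ is a closed connected Legendrian, $\Lambda_t:=\varphi^t(\Lambda)$, and the \emph{front} of $\Lambda$ is $\pi_M(\Lambda)$. A chord of length $t>0$ is a point of $\Lambda\cap\Lambda_t$.
\end{itemize}

Our first result makes no assumption on $M$.

\begin{thm}\label{thm:sphere}
Every Legendrian homotopy sphere in $S^*M$ has the chord property.
\end{thm}

The second makes no assumption on the diffeomorphism type or the Maslov class of $\Lambda$. When $M$ is negatively curved, a subgroup of $\Gamma$ is \emph{convex cocompact} if it acts cocompactly on a nonempty closed convex subset of $X$.

\begin{thm}\label{thm:neg}
Let $M$ have negative sectional curvature. If the image of $\pi_1(\Lambda)\to\Gamma$ lies in a convex cocompact subgroup of infinite index, then $\Lambda$ has the chord property. If $M$ is a hyperbolic $3$-manifold, it suffices that the image has infinite index.
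\end{thm}

\begin{cor}
Let $M$ have sectional curvature at most $-1$. Then $\Lambda$ has the chord property in each of the following cases.
\begin{enumerate}
\item $\pi_1(\Lambda)$ contains no nonabelian free group, e.g. $\Lambda$ is a torus.
\item $\pi_1(\Lambda)$ has $m$ generators, and all closed geodesics of $M$ are longer than a constant depending only on $m$.
\end{enumerate}
\end{cor}
\begin{proof}
In (1) the image of $\pi_1(\Lambda)$ is trivial or cyclic, by the Tits alternative. In (2) it is free and quasi-isometrically embedded, by \cite{KW}. In both cases it is convex cocompact of infinite index.
\end{proof}

The third result deals with the higher homotopy groups.

\begin{thm}\label{thm:higher}
Let $M$ and $\Lambda$ be orientable, with $w_2(T\Lambda)=\pi_M^*w_2(TM)|_\Lambda$. Suppose that, for some $k\ge2$, the map $\pi_k(M)\to H_k(M,\Lambda;\Q)$ is nonzero. Then $\Lambda$ has the chord property.
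\end{thm}

Here $H_*(M,\Lambda)$ is the homology of the mapping cone of $\pi_M|_\Lambda$.

For $n=2$ the conjecture is a theorem of Hutchings and Taubes \cite{HT}. In higher dimensions it is known for conormal bundles \cite{BCS}, for several $3$-dimensional bases \cite{GZ}, and for bases which admit a submersion from a product of spheres \cite{BC}. Zhou \cite{Zh} proved it for aspherical Legendrians over rationally inessential bases, and obtained a version of Theorem \ref{thm:higher} with $k=2$ and $\pi_2(\Lambda)=0$. The papers \cite{Zh,GZ,BC} combine a construction of Mohnke \cite{Mo} with relations in symplectic homology, of the kind by which Irie \cite{Ir} bounded the Hofer--Zehnder capacity of disk cotangent bundles. As observed in \cite{BC}, a negatively curved base seems to provide too few such relations. The proof of Theorem \ref{thm:neg} uses none. We do not prove the conjecture for all Legendrians; see section 7.

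\subsection{Idea of the proof}
Suppose that $\Lambda$ has no chord. When $\Gamma$ is large compared with $\pi_1(\Lambda)$, we argue on $X$ in three steps.
\begin{enumerate}
\item[(a):] The forward and the backward orbit of a lift of $\Lambda$ define sheaves $F$ and $G$. They are locally constant off the front, and they do not vanish at infinity.
\item[(b):] Let $g\in\Gamma$ move the front far away from itself. Since there is no chord, a linear functional on $gG$ near the first front extends to a global morphism $F\otimes gG\to F$.
\item[(c):] Near the second front, this morphism gives a nonzero map from a finite stage of $gG$ to a locally constant sheaf. But there are no such maps.
\end{enumerate}
Step (a) rests on the doubling of Guillermou \cite{Gu}, in the form given by Kuo and Li \cite{KL}, and on Kuo's wrapping of sheaves \cite{Ku}. The absence of chords is also exploited categorically in \cite{HSW}.

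For Theorem \ref{thm:higher}, a $k$-sphere in $M$ gives a non-nilpotent class in the mod $p$ homology of a double loop space. We use it to find twisted coefficients with which the constant loops of $M$ are null-homologous in the free loop space, while those of Mohnke's Lagrangian are not. This contradicts a form of Zhou's truncated transfer map \cite{Zh}. Killing the constant loops by twisting goes back to \cite{AFO}, and was developed for families of $2$-spheres in \cite{BDHO}.

\subsection{Organization of the paper}
Section 2 constructs the sheaf $F$. Section 3 contains the key lemma and carries out steps (b) and (c). Theorem \ref{thm:higher} is proved in section 4, and Theorems \ref{thm:sphere} and \ref{thm:neg} in section 5. The analysis needed for the transfer map is deferred to section 6. Section 7 gives a bound on the length of the chord.

\section{Sheaves associated with a Legendrian without chords}
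\subsection{Preliminaries}
Let $\kk$ be either $\F_2$ or the graded field $\F_2[u^{\pm1}]$ with $\deg u=1$. Every complex of $\kk$-modules is a direct sum of shifts of $\kk$. A \emph{sheaf} is an object of the unbounded derived category of sheaves of $\kk$-modules, and all functors are derived. The microlocal theory of \cite{KS} is available in this generality; see \cite{RS} and \cite[section 2]{KL}.

$\SSp(A)$ denotes the microsupport of $A$ with the zero section removed, so $A$ is locally constant if and only if $\SSp(A)=\emptyset$. We put $A^\vee:=\sHom(A,\kk)$. Let $N$ be a connected real analytic manifold, and let $\pr$ and $t$ be the two projections of $N\times\R$. We need the following results.

\begin{enumerate}
\item[(S1):] The estimates for proper direct images, tensor products and $\sHom$, and the involutivity of microsupports \cite[5.4.4, 5.4.14, 6.5.4]{KS}. In particular, suppose $\SSp(A)\cap\SSp(B)=\emptyset$. Then $\SSp(\sHom(A,B))$ consists of differences $\beta-\alpha$, where $\alpha$ is zero or in $\SSp(A)$ and $\beta$ is zero or in $\SSp(B)$. If moreover $A$ is constructible, then $\sHom(A,B)\cong A^\vee\otimes B$.
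\item[(S2):] Let $\psi_t$, $t\in I\ni0$, be a contact isotopy of $S^*N$, compactly supported over compact intervals, with homogeneous Hamiltonian $h_t$. A compactly supported sheaf $D$ on $N$ extends to a sheaf on $N\times I$, with support proper over $I$ and with microsupport $\{(\psi_tz;t,-h_t(\psi_tz))\mid z\in\SSp(D)\}$. Microstalks are preserved up to shift \cite{GKS}.
\item[(S3):] For a sheaf $A$ on $N\times\R$, every point of $\SSp(\pr_!A)$ is a limit of covectors $z_j$ such that $(z_j;t_j,\tau_j)\in\SSp(A)$ and $\tau_j\to0$ \cite[Theorem 1.16]{GS}.
\item[(S4):] Let $\Lambda\subset S^*N$ be a closed connected analytic Legendrian. Assume that $\Lambda$ is simply connected or that $\kk=\F_2[u^{\pm1}]$. For any Reeb flow and small $\varepsilon>0$, there is a compactly supported sheaf with microsupport $\Lambda_{-\varepsilon}\cup\Lambda_\varepsilon$ and microstalks of rank one.
\end{enumerate}
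(S4) is the doubling \cite[section 4]{KL} of a microsheaf of rank one on $\Lambda$. Over $\F_2$ the only obstruction to such a microsheaf is the Maslov class \cite[Part 10]{Gu}, and this obstruction disappears when $u$ is inverted.

\begin{lem}\label{lem:finite}
Let $\Lambda\subset S^*N$ be a closed analytic Legendrian, and let $A$ be a sheaf with $\SSp(A)\subset\Lambda$ and microstalks of finite rank.
\begin{enumerate}
\item If one stalk of $A$ has finite rank, then $A$ is constructible.
\item If $\kk=\F_2$, the cohomology sheaf $\mathcal H^j(A)$ is locally constant for all but finitely many $j$.
\end{enumerate}
\end{lem}
\begin{proof}
$A$ is constant along the simplices of a subanalytic triangulation adapted to the front \cite[8.2.5, 8.4.2]{KS}. A generization map $A_x\to A_{x'}$ is the restriction from a small ball around $x$ to a much smaller ball around $x'$. Interpolate by a generic increasing family of balls, whose conormals cross $\Lambda$ transversally finitely many times. By microlocal Morse theory \cite[5.4.17, 7.5.3]{KS}, the cone of this map is a finite extension of microstalks. It is zero unless $x$ lies on the front, which meets finitely many simplices. Both assertions follow.
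\end{proof}

\subsection{The sheaf of the forward orbit}
In the rest of this section we assume that $\Lambda\subset S^*M$ \emph{has no chord for} $h$, so that the $\Lambda_t$, $t\in\R$, are pairwise disjoint. After applying a small contact isotopy to both $\Lambda$ and $h$, we may assume that $\Lambda$ is analytic \cite[Corollary 6.25]{CE}. We also assume that $\Lambda$ is simply connected or $\kk=\F_2[u^{\pm1}]$.

Let $H\subset\Gamma$ be a subgroup of infinite index which contains the image of $\pi_1(\Lambda)$, and put $N:=H\backslash X$. Then $\Lambda$ lifts to a closed Legendrian in $S^*N$, again denoted by $\Lambda$. Let $\hat\Lambda\subset S^*N$ be the full preimage of the original Legendrian. Our assumption gives
\begin{equation}\label{eq:nochord}
\Lambda_t\cap\hat\Lambda=\emptyset\qquad(t\ne0).
\end{equation}

By (S2) and (S4) there is a compactly supported sheaf with microsupport $\Lambda_{-1}\cup\Lambda$. For $t>-1$, choose $h_t$ equal to $h$ near $\Lambda_t$ and to $0$ near $\Lambda_{-1}$. Then (S2) gives a sheaf $\cE$ on $N\times(-1,\infty)$, with support proper over $t$, such that
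\[
\SSp(\cE)=\{(z;t,0)\mid z\in\Lambda_{-1}\}\cup\{(z;t,-h(z))\mid z\in\Lambda_t\}.
\]
For $0\le a<b\le\infty$ we define
\[
F_{a,b}:=\pr_!(\cE\otimes\kk_{[a,b)}),\qquad F:=F_{0,\infty}.
\]
For $0<T<\infty$ the sheaf $F_{0,T}$ has compact support, and there is an exact triangle $F_{0,T}\to F\to F_{T,\infty}$. Moreover $\varinjlim_TF_{0,T}=F$ and $\varinjlim_TF_{T,\infty}=0$.

\begin{lem}\label{lem:ss}
$\SSp(F_{a,\infty})\subset\Lambda_a$. The microstalks of $F$ along $\Lambda$ have rank one.
\end{lem}
\begin{proof}
Let $\mathcal C$ be the direct image of $\cE\otimes\kk_{\{a\le t<s\}}$ along the variable $t$. It is a sheaf on $N\times\R_s$ which vanishes for $s\le a$. Integrating over $s$ first, we get $\pr_!\mathcal C\cong F_{a,\infty}[-1]$. By (S1), each $(z;s,\sigma)\in\SSp(\mathcal C)$ is of one of three types:
\[
\text{(i) }z\in\Lambda_{-1},\ \sigma=0;\qquad\text{(ii) }z\in\Lambda_a;\qquad\text{(iii) }s\ge a,\ z\in\Lambda_s,\ \sigma=-h(z).
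\]
Near a point of type (i), $\SSp(\mathcal C)$ lies in $\{\sigma=0\}$. By involutivity, the set of such points is invariant under translation in $s$. It is therefore empty, since $\mathcal C=0$ for $s\le a$. In (S3), points of type (iii) cannot converge to a nonzero covector while $\sigma\to0$. This proves the first assertion.

The fiber of $F\to\cE|_{t=0}$ is $\pr_!(\cE\otimes\kk_{(0,\infty)})$, whose microsupport lies in $\Lambda_{-1}$ by (S1) and (S3). Hence $F$ and $\cE|_{t=0}$ have the same microstalks along $\Lambda$.
\end{proof}

\begin{lem}\label{lem:orth}
Let $0<T<\infty$, and let $A$ be a sheaf on $N$ with $\SSp(A)\subset\hat\Lambda$.
\begin{enumerate}
\item $\RHom(F_{T,\infty},A)=0$. If $\SSp(A)\cap\Lambda=\emptyset$, then $\RHom(F,A)=0$.
\item $\RHom(A,F_{0,T})=0$.
\item There is a compact set $C_T\subset N$ containing the support of $F_{0,T}$, such that $\RHom(F_{0,T}|_B,A')=0$ for every open set $B\supset C_T$ and every locally constant sheaf $A'$ on $B$.
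\end{enumerate}
\end{lem}
\begin{proof}
(1): Put $\mathcal A:=t_*\sHom(\cE,\pr^!A)$. By \eqref{eq:nochord}, $\SSp(A)$ does not meet $\Lambda_{-1}$, so the microsupports of $\cE$ and $\pr^!A$ are disjoint. By (S1), $\mathcal A$ is locally constant away from those $t$ for which $\Lambda_t$ meets $\SSp(A)$. By \eqref{eq:nochord}, only $t=0$ can occur. Now
\[
\RHom(F_{a,b},A)=\RHom(\kk_{[a,b)},\mathcal A),
\]
and this vanishes whenever $\mathcal A$ is constant on an open interval containing $[a,b)$.

(2): By (S1), $\cE\otimes\kk_{[0,T)}\cong\sHom(\kk_{(0,T]},\cE)$. Hence
\[
\RHom(A,F_{0,T})=\RHom\bigl(\kk_{(0,T]},\,t_*\sHom(\pr^{-1}A,\cE)\bigr).
\]
As before, the second argument is constant on $(0,\infty)$, so this vanishes.

(3): Let $C_T$ be the projection to $N$ of the part of the support of $\cE$ over $[-1/2,T+1]$. Repeat the proof of (1) on $B\times(-1/2,T+1)$.
\end{proof}

\subsection{Behavior at infinity}
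\begin{lem}\label{lem:infinity}
The support of $F$ is not compact. If $\kk=\F_2$, then $\mathcal H^j(F)=0$ for all large $j$.
\end{lem}
\begin{proof}
Suppose that the support is compact. As $N$ is not compact, $F$ has a zero stalk, so $F$ is constructible by Lemmas \ref{lem:finite} and \ref{lem:ss}. By Lemma \ref{lem:orth} (2) and (S1),
\[
\RHom(F,F)\cong\RHom(F,F_{T,\infty})\cong R\Gamma_c(N;F^\vee\otimes F_{T,\infty}),
\]
compatibly with increasing $T$. The direct limit of the right hand side is zero. Thus $F=0$, which contradicts Lemma \ref{lem:ss}.

Let $\kk=\F_2$. For large $J$ the truncation $\tau_{>J}F$ is locally constant by Lemma \ref{lem:finite} (2). The map $F\to\tau_{>J}F$ then vanishes by Lemma \ref{lem:orth} (1), so $\tau_{>J}F=0$.
\end{proof}

Let $\Lambda^-$ be the image of $\Lambda$ under $(x,\xi)\mapsto(x,-\xi)$. It has no chord for $h^-(x,\xi):=h(x,-\xi)$, because this map conjugates the flow of $h^-$ to $\varphi^{-t}$. We denote by $G$ and $G_{a,b}$ the sheaves constructed from $(\Lambda^-,h^-)$. They satisfy the same lemmas, with $\SSp(G)=\Lambda^-$.

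\section{Chords between distant lifts}
The goal of this section is the following.

\begin{prop}\label{prop:cover}
$\Lambda$ has the chord property in each of the following cases.
\begin{enumerate}
\item[(I)] $\Lambda$ is simply connected and $\Gamma$ is infinite.
\item[(II)] $M$ is negatively curved, and $\pi_1(\Lambda)$ maps into a convex cocompact subgroup $H$ of infinite index.
\item[(III)] $M$ fibers over $S^1$ with connected aspherical fiber $S$, and $\pi_1(\Lambda)$ maps into $H=\pi_1(S)$.
\end{enumerate}
\end{prop}

Suppose that $\Lambda$ has no chord for some $h$. We apply section 2 with $H=1$ and $\kk=\F_2$ in case (I), and with $\kk=\F_2[u^{\pm1}]$ in cases (II) and (III).

Let $q:X\to N$ be the covering, and write $\tilde B:=q^{-1}(B)$ for $B\subset N$. In cases (II) and (III), $N$ is exhausted by relatively compact open sets $B$ with $\tilde B$ contractible. These are neighborhoods of the convex core in (II), and the sets $S\times(-r,r)$ in (III).

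Fix a compact connected domain $U\subset N$ which contains the front of $\Lambda$, such that all components of $N\setminus U$ are unbounded. If $N$ has two ends, we also require that $U$ separates them. Both $F$ and $G$ are locally constant on $N\setminus U$.

\subsection{Choice of a distant lift}
\begin{lem}\label{lem:two}
In case (III), and in case (I) when $\Gamma$ has two ends, $F$ is nonzero near each of the two ends of $N$.
\end{lem}
\begin{proof}
Suppose that $F$ vanishes near one end. Then $F$ is constructible by Lemma \ref{lem:finite}, and it is nonzero near the other end $e$ by Lemma \ref{lem:infinity}. Let $\theta$ be a deck transformation of $N$ of infinite order which preserves each end. Then $\theta\Lambda\subset\hat\Lambda$ is disjoint from $\Lambda$.

For a locally constant sheaf $E$ of finite rank on $N$, put $A:=F^\vee\otimes\theta F\otimes E$. By (S1), Verdier duality and Lemma \ref{lem:orth} (1),
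\begin{align*}
R\Gamma(N;A)&=\RHom(F,\theta F\otimes E)=0,\\
R\Gamma_c(N;A)^\vee&=\RHom(\theta F,F\otimes E^\vee)[n]=0.
\end{align*}
Therefore $\varinjlim_CR\Gamma(N\setminus C;A)=0$, where $C$ runs over compact sets. Near $e$, the sheaf $A_0:=F^\vee\otimes\theta F$ is locally constant, nonzero and of finite rank.

In case (III) we have $N=S\times\R$, so we may choose $E$ equal to $A_0^\vee$ near $e$. The identity of $A_0$ then gives a nonzero class at $e$, a contradiction.

In case (I) take $E=\kk$. It suffices to show that the lowest cohomology sheaf of $A_0$ has trivial monodromy near $e$, since its sections then give a nonzero class at $e$. Let $\Sigma\subset X$ be a closed hypersurface separating the ends. There is a compact set $C$ in which all loops of $\Sigma$ contract. A loop lying beyond $\theta^j\Sigma$ bounds a disk in $X$. Cut this disk along $\theta^j\Sigma$, and fill the resulting circles inside $\theta^jC$. When $\theta^j\Sigma$ is close enough to $e$, the new disk lies in the region where $A_0$ is locally constant.
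\end{proof}

\begin{lem}\label{lem:far}
There are components $\Omega,\Omega'$ of $N\setminus U$ with $F|_\Omega\ne0$ and $G|_{\Omega'}\ne0$, and with the following property. For every compact $C\subset N$ there is $g\in\Gamma$ such that
\[
g\tilde C\subset\tilde\Omega,\qquad g^{-1}\tilde C\subset\tilde\Omega'.
\]
\end{lem}
\begin{proof}
Components on which $F$, respectively $G$, is nonzero exist by Lemma \ref{lem:infinity}. In case (I) with one end, every $g$ outside a finite set will do. In the situation of Lemma \ref{lem:two}, we may take $\Omega\neq\Omega'$, and let $g$ be a lift of a suitable power of $\theta$.

There remain case (I) with infinitely many ends, and case (II). Let $\partial X$ be the space of ends in the former and the visual boundary in the latter. Let $\partial H\subset\partial X$ be the limit set of $H$, which is empty in case (I). Since $H$ acts cocompactly on $(X\cup\partial X)\setminus\partial H$, the set $\tilde\Omega$ contains $V\cap X$ for an open neighborhood $V$ of some point of $\partial X\setminus\partial H$. Likewise $\tilde\Omega'\supset V'\cap X$. We may assume that $V$ and $V'$ do not meet $\partial H$.

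$\Gamma$ acts on $\partial X$ as a non-elementary convergence group with full limit set. Hence some loxodromic $g_0$ has its attracting point in $V$ and its repelling point in $V'$ \cite[Theorem 2R]{Tu}. The compact set $\tilde C\cup\partial H$ contains neither point. So $g=g_0^j$ works for large $j$.
\end{proof}

\begin{lem}\label{lem:functional}
For every relatively compact open $B\subset N$ there is a compact $C\supset B$ with the following property. Let $A$ be a locally constant sheaf near $\tilde C$, let $x\in\tilde B$, and let $0\ne v\in H^a(A_x)$. In case (I), assume that $A$ has no cohomology in degrees $>a$. Then there is a morphism $A|_{\tilde B}\to\kk[-a]$ which sends $v$ to $1$.
\end{lem}
\begin{proof}
In cases (II) and (III), let $C$ contain an open set $B'\supset B$ with $\tilde B'$ contractible. Then $A$ is constant on $\tilde B'$. In case (I), choose $C$ so that every loop in $B$ contracts in $C$. Then $\mathcal H^a(A)$ is constant on $B$, and we compose the truncation map $A\to\mathcal H^a(A)[-a]$ with a linear functional.
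\end{proof}

\subsection{Key lemma}
From now on $F$, $G$, $F_{a,b}$ and $G_{a,b}$ denote the pullbacks to $X$. Parts (1) and (3) of Lemma \ref{lem:orth} remain valid on $X$, with $\hat\Lambda$ and $B$ replaced by their preimages. Indeed, $\RHom(q^{-1}A_1,A_2)=\RHom(A_1,q_*A_2)$. Locally $q_*A_2$ is the product of the branches of $A_2$, and the microsupport of a product lies in the closure of the union of the microsupports of its factors.

\begin{lem}\label{lem:key}
Suppose that $\tilde U\cap g\tilde U=\emptyset$. For every $T>0$ and $j\in\Z$, any morphism $F_{0,T}\otimes gG\to F[j]$ extends to a morphism $F\otimes gG\to F[j]$.
\end{lem}
\begin{proof}
It suffices to show that
\[
\RHom(F_{T,\infty}\otimes gG,F)=\RHom\bigl(F_{T,\infty},\sHom(gG,F)\bigr)
\]
vanishes. Near each point of $X$, one of $F$ and $gG$ is locally constant. By (S1), the microsupport of $\sHom(gG,F)$ is thus contained in the union of $\SSp(F)$ and the antipodal image of $\SSp(gG)$. Both lie in the preimage of $\hat\Lambda$, so Lemma \ref{lem:orth} (1) applies.
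\end{proof}

\subsection{Proof of Proposition \ref{prop:cover}}
The proof has three steps.

\textbf{Step 1: choices.}
Take $\Omega,\Omega'$ from Lemma \ref{lem:far}, points $x\in\Omega$, $y\in\Omega'$, and nonzero classes $v\in H^a(F_x)$, $w\in H^b(G_y)$. In case (I), let $a$ and $b$ be the highest degrees in which these stalks are nonzero. They exist by Lemma \ref{lem:infinity}. Choose $T$ so that $v$ and $w$ come from $F_{0,T}$ and $G_{0,T}$.

Let $B\subset N$ be a relatively compact open set with $\tilde B$ connected. We choose it to contain $U$, $x$, $y$, and the sets $C_T$ of Lemma \ref{lem:orth} (3) for both $F$ and $G$. Take $C$ from Lemma \ref{lem:functional}, and then $g$ from Lemma \ref{lem:far}. Then $F$ is locally constant near $g\tilde C$, $gG$ is locally constant near $\tilde C$, and $\tilde U\cap g\tilde U=\emptyset$.

Lift $x$ to the component of $\tilde\Omega$ which contains $g\tilde B$, and $y$ to the component of $\tilde\Omega'$ which contains $g^{-1}\tilde B$. Then $x\in\tilde B$ and $gy\in g\tilde B$. These two points lie in one component of $X\setminus\tilde U$, and also in one component of $X\setminus g\tilde U$. Since $H_1(X)=0$, the Mayer--Vietoris sequence shows that they are joined by a path in $X\setminus(\tilde U\cup g\tilde U)$.

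Both $F$ and $gG$ are locally constant near this path. Let $v'\in H^a(F_{gy})$ and $w'\in H^b((gG)_x)$ be the parallel transports of $v$ and $gw$ along it. They are nonzero.

\textbf{Step 2: a global morphism.}
By Lemma \ref{lem:functional} there is $\ell:gG|_{\tilde B}\to\kk[-b]$ with $\ell(w')=1$. As the support of $F_{0,T}$ lies in $\tilde B$, the composition
\[
F_{0,T}\otimes gG\xrightarrow{\ 1\otimes\ell\ }F_{0,T}[-b]\longrightarrow F[-b]
\]
is defined on all of $X$. By Lemma \ref{lem:key} it extends to $\mu:F\otimes gG\to F[-b]$. Since $v$ comes from $F_{0,T}$, we have $\mu(v\otimes w')=v$ at $x$. Morphisms of locally constant sheaves commute with parallel transport, so
\[
\mu(v'\otimes gw)=v'\qquad\text{at }gy.
\]

\textbf{Step 3: the contradiction.}
Apply Lemma \ref{lem:functional} to $g^{-1}F$. We get $m:F|_{g\tilde B}\to\kk[-a]$ with $m(v')=1$. Then $m\circ\mu$ sends $v'\otimes gw$ to $1$. Since $w$ comes from $G_{0,T}$, the restriction of $m\circ\mu$ to $F\otimes gG_{0,T}$ is nonzero. By adjunction we obtain a nonzero morphism
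\[
gG_{0,T}|_{g\tilde B}\longrightarrow(F|_{g\tilde B})^\vee[-a-b].
\]
Its target is locally constant. This contradicts Lemma \ref{lem:orth} (3) for $G$.\qed

\section{Proof of Theorem \ref{thm:higher}}
In this section $\cL Z$ is the free loop space of $Z$, and homology has coefficients in $\F_p$.

\subsection{Transfer to a Lagrangian}
The following statement is a geometric form of the truncated transfer of \cite{Zh}. It is proved in section 6.

\begin{prop}\label{prop:transfer}
Let $M$ be orientable, and fix $h$. Let $P$ be a compact manifold with boundary, containing $M$ as a submanifold of its interior $\mathring P$. Let $\gamma:P\to\cL M$ be a smooth family of loops whose restriction to $M$ is the inclusion of the constant loops. Then there is a constant $c>0$ with the following property.

Let $L\subset\{h\le1\}$ be a closed orientable Lagrangian with $w_2(TL)=\pi_M^*w_2(TM)|_L$, such that the periods of $\lambda|_L$ lie in $a\Z$ for some $a>c$. Then there are a manifold $\cM$ with $\dim\cM=\dim P$, a proper cooriented smooth map $\rho:\cM\to\mathring P$, and a continuous map $e:\cM\to\cL L$, such that:
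\begin{enumerate}
\item $\rho$ is transverse to $M$ and $\rho^{-1}(M)=L$. On $L$, $\rho$ equals $\pi_M$ and $e$ is the inclusion of the constant loops.
\item $\gamma\circ\rho$ and $\pi_M\circ e$ are homotopic as maps $\cM\to\cL M$.
\end{enumerate}
\end{prop}

Recall that for such a map $\rho$ and any fibration $\cD\to\mathring P$, the Pontryagin--Thom construction gives an Umkehr map $\rho^!:H_*(\cD)\to H_*(\rho^*\cD)$. It commutes with restriction to transverse submanifolds of $\mathring P$.

\subsection{A class in the double loop space}
Assume the hypothesis of Theorem \ref{thm:higher}. Choose $\sigma:S^k\to M$ which is nonzero in $H_k(M,\Lambda;\Q)$. Let $Y$ be a topological group model of the infinite loop space $QS^k=\Omega^\infty\Sigma^\infty S^k$.

For finite complexes, stable cohomotopy and cohomology agree rationally. Applying this to the mapping cone of $\Lambda\to M$, we find a based map $f:(M,x_0)\to(Y,1)$ with
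\begin{equation}\label{eq:f}
f\circ\pi_M|_\Lambda\ \text{null-homotopic},\qquad [f\circ\sigma]=d\ne0\ \text{ in }\pi_k(Y)=\Z.
\end{equation}
Fix an odd prime $p$ which does not divide $d$.

\begin{lem}\label{lem:class}
There is a homogeneous class $w$ in the augmentation ideal of $H_*(\Omega^2M)$ such that $z:=f_*w$ is not nilpotent in the Pontryagin ring $H_*(\Omega^2Y)$.
\end{lem}
\begin{proof}
We take $w=\sigma_*w_0$ with $w_0\in H_*(\Omega^2S^k)$. If $k=2$, let $w_0=[1]-[0]$ in $H_0(\Omega^2S^2)=\F_p[\Z]$. Then $z=[d]-[0]$ is not nilpotent in $H_0(\Omega^2Y)=\F_p[\Z]$.

Let $k\ge3$. The map $f\circ\sigma$ is the stabilization $S^k\to QS^k$ followed by the infinite loop map of degree $d$. The latter is a $p$-local equivalence, so it induces a ring automorphism of $H_*(\Omega^2Y)=H_*(QS^{k-2})$. This ring is the free graded commutative algebra on the admissible Dyer--Lashof operations on the fundamental class $\iota$ \cite[I.4]{CLM}. If $k$ is even, $\iota$ is a polynomial generator. If $k$ is odd, $\beta Q^{(k-1)/2}\iota$ is a polynomial generator, of degree $p(k-1)-2$. These classes come from $H_*(\Omega^2S^k)$, the second as the Bockstein of the top operation of a double loop space \cite[III.3]{CLM}. Let $w_0$ be such a preimage.
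\end{proof}

Let $\cD$ be the space of pairs $(\gamma,\delta)$, where $\gamma\in\cL M$ and $\delta:D^2\to Y$ has boundary value $f\circ\gamma$. Thus $\cD\to\cL M$ is the pullback of the fibration $\operatorname{Map}(D^2,Y)\to\cL Y$. The group $\Omega^2Y$, viewed as maps $D^2\to Y$ equal to $1$ on the boundary, acts on $\cD$ by pointwise multiplication. Over the constant loops, the constant disks identify $\cD|_M$ with $M\times\Omega^2Y$.

\begin{lem}\label{lem:kill}
$z^{n+1}$ annihilates $H_*(\cD)$. In particular, $[M]\times z^{n+1}\in H_*(\cD|_M)$ maps to zero in $H_*(\cD)$.
\end{lem}
\begin{proof}
Let $\cD_0$ be the fiber over $x_0$ of the fibration $\cD\to M$, $(\gamma,\delta)\mapsto\gamma(0)$. By the Eckmann--Hilton argument, the action of $s\in\Omega^2M$ on $\cD_0$ is homotopic to attaching the sphere $f\circ s$ to $\delta$ at the base point.

Regard $s$ as a loop $(s_r)_{0\le r\le1}$ of based loops, and let $s_{\le r}$ be the disk swept out up to time $r$. Concatenate $\gamma$ with $s_r$, and attach $f\circ s_{\le r}$ to $\delta$. As $r$ varies, this gives a homotopy from the projection $\Omega^2M\times\cD_0\to\cD_0$ to the action map. Since $w$ lies in the augmentation ideal, $z$ acts as zero on $H_*(\cD_0)$.

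The Serre spectral sequence of $\cD\to M$ is a spectral sequence of $H_*(\Omega^2Y)$-modules, and $z$ acts as zero on its $E^2$ page. Hence $z$ lowers the filtration of $H_*(\cD)$, which has at most $n+1$ steps.
\end{proof}

\subsection{Proof of Theorem \ref{thm:higher}}
The null-homology in Lemma \ref{lem:kill} is carried by a finite complex which contains $M$ and maps to $\cL M$. Thickening it to a manifold, we obtain $P$ and $\gamma$ as in Proposition \ref{prop:transfer}, such that $[M]\times z^{n+1}$ vanishes in $H_*(\gamma^*\cD)$. Let $c$ be the constant of that proposition. We show that $\Lambda$ has a chord of length at most $c$.

Otherwise there is $T>c$ such that $\Lambda$ has no chord of length $\le T$. Following Mohnke \cite{Mo}, regard $\Lambda$ as a subset of $\{h=1\}$ and consider
\[
\Lambda\times[0,T]\times(0,1]\to T^*M,\qquad(\zeta,t,r)\mapsto r\varphi^t(\zeta).
\]
This is an embedding, and it pulls $\lambda$ back to $r\,dt$. Choose a simple closed curve in $[0,T]\times(0,1]$ enclosing an area $a>c$. The image of its product with $\Lambda$ is a Lagrangian $L\cong\Lambda\times S^1$ with periods $a\Z$. The map $\pi_M|_L$ factors up to homotopy through $\pi_M|_\Lambda$. Hence $L$ satisfies the hypotheses of Proposition \ref{prop:transfer}, and $f\circ\pi_M|_L$ is null-homotopic by \eqref{eq:f}.

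Put $\cD':=\rho^*\gamma^*\cD$. By (1) of the proposition, $\cD'|_L=L\times\Omega^2Y$, and the Umkehr map of $\rho|_L$ sends $[M]\times z^{n+1}$ to $\pm[L]\times z^{n+1}$. Umkehr maps commute with the inclusions $M\subset\mathring P$ and $L\subset\cM$. So $[L]\times z^{n+1}$ maps to zero in $H_*(\cD')$.

On the other hand, by (2), $\cD'$ is induced by a map $\cM\to\cL Y$ homotopic to $f\circ\pi_M\circ e$, which is null-homotopic. Thus $\cD'$ is fiber homotopy trivial. By (1), the map $m\mapsto e(m)(0)$ retracts $\cM$ onto $L$. Therefore $H_*(\cD'|_L)\to H_*(\cD')$ is injective. This contradicts $z^{n+1}\ne0$.\qed

\section{Proofs of Theorems \ref{thm:sphere} and \ref{thm:neg}}
Chords project to chords. We may therefore replace $M$ by a finite cover, and $\Lambda$ by a component of its preimage.

\subsection{Proof of Theorem \ref{thm:sphere}}
The case $n=2$ is contained in \cite{HT}. Let $n\ge3$, so that $\Lambda$ is simply connected. If $\Gamma$ is infinite, apply Proposition \ref{prop:cover} (I).

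If $\Gamma$ is finite, we may assume that $M$ is simply connected. Let $k>0$ be the least degree with $H_k(M;\Q)\ne0$. Then $k\ge2$, and $H_k(M;\Q)$ is spanned by spheres, by the rational Hurewicz theorem. Poincar\'e duality gives $H_{n-1}(M;\Q)=0$. Hence $k\ne n-1$ and $H_k(\Lambda;\Q)=0$, so that $\pi_k(M)\to H_k(M,\Lambda;\Q)$ is nonzero.

If $n>3$, the condition on $w_2$ holds because $H^2(\Lambda;\F_2)=0$. If $n=3$, it holds because $S^2$ and all orientable $3$-manifolds are spin. Now apply Theorem \ref{thm:higher}.\qed

\subsection{Proof of Theorem \ref{thm:neg}}
The first assertion is Proposition \ref{prop:cover} (II). For the second, we may assume that $M$ is orientable. The image $H$ of $\pi_1(\Lambda)$ is finitely generated. By the tameness theorem \cite{CG} and Canary's covering theorem \cite{Ca}, a finitely generated subgroup of a closed hyperbolic $3$-manifold group is either convex cocompact, or contains with finite index the fiber group of a finite cover which fibers over $S^1$.

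In the first case apply Proposition \ref{prop:cover} (II). In the second, pass to this cover. The new image of $\pi_1(\Lambda)$ has finite, hence trivial, image in $\pi_1(S^1)$, so Proposition \ref{prop:cover} (III) applies.\qed

\section{Proof of Proposition \ref{prop:transfer}}
We count annuli with one boundary on $L$ and the other on the cotangent fibers over a loop. The second boundary condition is that of Abbondandolo and Schwarz \cite{AS}.

\subsection{The moduli space}
Choose vector fields $Z_{\nu,t}$ on $M$, depending smoothly on $(\nu,t)\in P\times S^1$, such that $Z_{\nu,t}(\gamma_\nu(t))=\dot\gamma_\nu(t)$, and $Z_{\nu,t}=0$ for $\nu\in M$. Put
\[
K_{\nu,t}(x,\xi):=\xi(Z_{\nu,t}(x)),\qquad c:=1+\max_{\nu,t}\max_{\{h\le1\}}|K_{\nu,t}|.
\]
Let $\omega=d\lambda$ and $\omega(X_K,\cdot)=-dK$. Let $J$ be an $\omega$-compatible almost complex structure which is invariant under fiberwise scaling outside a compact set. Consider pairs $(\nu,u)$, where $\nu\in P$ and $u:[0,1]\times S^1\to T^*M$ satisfies
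\begin{gather*}
\partial_su+J\bigl(\partial_tu-X_{K_{\nu,t}}(u)\bigr)=0,\\
u(0,t)\in T^*_{\gamma_\nu(t)}M,\qquad u(1,\cdot)\text{ is a contractible loop in }L.
\end{gather*}
By Stokes's theorem,
\[
E(u):=\int|\partial_su|^2\,ds\,dt=\int_{s=1}(u^*\lambda-K\,dt)-\int_{s=0}(u^*\lambda-K\,dt).
\]
The integrand on $s=0$ vanishes identically, and $\int_{s=1}u^*\lambda=0$. Hence $E(u)<c$. For $\nu\in M$ we get $E(u)=0$, so the solutions over $M$ are the constant maps to $L$.

\subsection{Compactness}
Let $\psi_t$ be the flow of $X_{K_{\nu,t}}$, which is the cotangent lift of an isotopy of $M$. For $t\in[-1,2]$ put $v(s,t):=\psi_t^{-1}(u(s,t))$. Then $v$ is holomorphic for $J_t:=\psi_t^*J$, and $v(0,t)$ lies in the fixed fiber $T^*_{\gamma_\nu(0)}M$. The points $v(1,t)$ lie in a compact set independent of $(\nu,u)$.

The $J_t$ form a compact family of structures which are scale invariant at infinity. The graph of $v$ is therefore a holomorphic curve of uniformly bounded area in a uniformly tame almost complex manifold $\mathbb C\times T^*M$. Apart from the sides $t=-1,2$ and a fixed compact set, its boundary lies on the tame Lagrangian $\{s=0\}\times T^*_{\gamma_\nu(0)}M$.

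If $v(s,t)$ is far from that compact set for some $t\in[0,1]$, then the path $s\mapsto v(s,t)$ passes through many disjoint balls of a fixed small radius. By the monotonicity lemma \cite{Si}, each of them carries a definite amount of area. This gives a uniform $C^0$ bound for $u$.

No sphere, and no disk with boundary on a fiber, can bubble off, by exactness. A nonconstant disk with boundary on $L$ has area at least $a>c$, so it cannot bubble off either. Thus the space of solutions is compact.

\subsection{Transversality and orientations}
Measured against the vertical distribution, both boundary loops have Maslov index zero. As the annulus has Euler characteristic zero, the problem has Fredholm index zero for each fixed $\nu$.

Consider the family over $M$, which has index $n$, at a constant solution $y\in L$. An element of the kernel of its linearization is a holomorphic annulus in $T_y(T^*M)$. One boundary lies on $T_yL$, and the other on an affine Lagrangian parallel to the fiber. By Stokes's theorem it is constant. So the kernel is $T_yL$, of dimension $n$, and the linearization is onto.

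It follows that the full problem is regular for $\nu$ near $M$, and that the projection to $P$ is transverse to $M$ with preimage $L$. Since the solution space is compact, a small generic inhomogeneous term, vanishing for $\nu$ near $M$, makes it regular and keeps it compact. Let $\cM$ be the part over $\mathring P$, and put $\rho(\nu,u):=\nu$ and $e(\nu,u):=u(1,\cdot)$. Then $\rho$ is proper and (1) holds. The loops $\pi_M(u(s,\cdot))$ give the homotopy in (2).

A coorientation of $\rho$ is an orientation of the determinant line of the linearized operator at fixed $\nu$. Both boundary subbundles are orientable. By \cite[Theorem 1.1]{Ge}, the first Stiefel--Whitney class of this line, evaluated on a loop of annuli, is then the sum of $w_2$ of the two boundary subbundles on the two boundary tori. These tori are homotopic in $T^*M$. So the sum is the value of $\pi_M^*w_2(TM)+w_2(TL)$ on a torus in $L$, which is zero. Hence $\rho$ is coorientable.\qed

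\section{Quantitative refinement}
When $\Gamma$ is finite, Theorem \ref{thm:sphere} holds with a uniform bound.

\begin{thm}
Let $n\ge3$ and let $\Gamma$ be finite. For every contact form on $S^*M$ there is $c>0$ such that every Legendrian homotopy sphere has a chord of length at most $c$.
\end{thm}
\begin{proof}
We may assume that $M$ is simply connected. Take $k\ne n-1$ as in section 5.1, and $\sigma:S^k\to M$ nonzero in $H_k(M;\Q)$. Choose $f:M\to QS^k$ of nonzero degree on $\sigma$. The group $\pi_{n-1}(QS^k)$ is finite. After multiplying $f$ by its order, \eqref{eq:f} holds for all homotopy spheres $\Lambda$ at once. The constant $c$ in section 4.3 depends only on $f$, the choices made from it, and $h$.
\end{proof}

The argument of section 3 gives no such bound, because $g$ depends on $\Lambda$. It also needs a lift of $\Lambda$ whose front is far from that of a given lift. For this reason we cannot treat Legendrians whose fundamental group maps onto a subgroup of finite index. For hyperbolic $3$-manifolds, Theorem \ref{thm:neg} shows that this is the only case left.

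\begin{thebibliography}{BDHO}
\bibitem[AS]{AS} A. Abbondandolo, M. Schwarz, \emph{On the Floer homology of cotangent bundles}, Comm. Pure Appl. Math. 59 (2006).
\bibitem[AFO]{AFO} P. Albers, U. Frauenfelder, A. Oancea, \emph{Local systems on the free loop space and finiteness of the Hofer--Zehnder capacity}, Math. Ann. 367 (2017).
\bibitem[Ar]{Ar} V. I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys 41 (1986).
\bibitem[BDHO]{BDHO} J.-F. Barraud, M. Damian, V. Humili\`ere, A. Oancea, \emph{Floer homology with DG coefficients. Applications to cotangent bundles}, arXiv:2404.07953.
\bibitem[BC]{BC} F. Bro\'ci\'c, D. Cant, \emph{Lengths of Reeb chords and Viterbo restriction}, arXiv:2606.16270.
\bibitem[BCS]{BCS} F. Bro\'ci\'c, D. Cant, E. Shelukhin, \emph{The chord conjecture for conormal bundles}, Math. Ann. (2025).
\bibitem[CG]{CG} D. Calegari, D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).
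\bibitem[Ca]{Ca} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).
\bibitem[CE]{CE} K. Cieliebak, Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.
\bibitem[CLM]{CLM} F. Cohen, T. Lada, J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, 1976.
\bibitem[Ge]{Ge} P. Georgieva, \emph{The orientability problem in open Gromov--Witten theory}, Geom. Topol. 17 (2013).
\bibitem[Gu]{Gu} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).
\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara, P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
\bibitem[GS]{GS} S. Guillermou, P. Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, in Homological mirror symmetry and tropical geometry, Springer, 2014.
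\bibitem[GZ]{GZ} K. Guo, Z. Zhou, \emph{The Arnol'd chord conjecture for $ST^*T^3$}, arXiv:2606.15318.
\bibitem[HSW]{HSW} M. Hu, V. Shende, D. Wang, \emph{A proper dg algebra which does not cogenerate}, arXiv:2609.34193.
\bibitem[HT]{HT} M. Hutchings, C. H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions, II}, Geom. Topol. 17 (2013).
\bibitem[Ir]{Ir} K. Irie, \emph{Hofer--Zehnder capacity of unit disk cotangent bundles and the loop product}, J. Eur. Math. Soc. 16 (2014).
\bibitem[KW]{KW} I. Kapovich, R. Weidmann, \emph{Nielsen methods and groups acting on hyperbolic spaces}, Geom. Dedicata 98 (2003).
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[Ku]{Ku} C. Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).
\bibitem[KL]{KL} C. Kuo, W. Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.
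\bibitem[Mo]{Mo} K. Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. 154 (2001).
\bibitem[RS]{RS} M. Robalo, P. Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54 (2018).
\bibitem[Si]{Si} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in Holomorphic curves in symplectic geometry, Birkh\"auser, 1994.
\bibitem[Tu]{Tu} P. Tukia, \emph{Convergence groups and Gromov's metric hyperbolic spaces}, New Zealand J. Math. 23 (1994).
\bibitem[Zh]{Zh} Z. Zhou, \emph{On the minimal symplectic area of Lagrangians}, J. Symplectic Geom. 20 (2022).
\end{thebibliography}
\end{document}
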